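# Hölder continuity of the gradient of fractional $p$-harmonic functions for $1<p<2$ and for $p\ge 2/(1-s)$

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Let $n\ge2$ and $0<s<1<p<\infty$. Put
$$J(t)=|t|^{p-2}t,\qquad k(z)=|z|^{-n-sp},\qquad \mathcal Lu(x)=\mathrm{PV}\!\int J\big(u(x+z)-u(x)\big)k(z)\,dz .$$
A function $u$ is *$(s,p)$-harmonic* in an open set $\Omega\subset\mathbb R^n$ if $u\in W^{s,p}_{\rm loc}(\Omega)$, $\int|u|^{p-1}(1+|x|)^{-n-sp}dx<\infty$, and
$$\iint J(u(x)-u(y))(\varphi(x)-\varphi(y))k(x-y)\,dx\,dy=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).$$
We write
$$\mathcal N(u;B_r(x_0))=\|u\|_{L^\infty(B_r(x_0))}+\Big(r^{sp}\int_{|z|>r}|u(x_0+z)|^{p-1}k(z)\,dz\Big)^{1/(p-1)}.$$

Classical $p$-harmonic functions are $C^{1,\alpha}$ for every $p>1$. Whether the same holds for all $(s,p)$-harmonic functions is a well-known open problem.

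**Best previous results.** I quote the literature from memory and could not check for recent preprints.

- Di Castro, Kuusi and Palatucci proved Hölder continuity.
- Brasco, Lindgren and Schikorra [BLS] for $p\ge2$, and Garain and Lindgren [GL] for $p<2$, reached every exponent below $\min\{1,sp/(p-1)\}$.
- Bögelein, Duzaar, Liao, Molica Bisci and Servadei reached every exponent below $1$ for $p\le2$, and below $\min\{1,sp/(p-2)\}$ for $p>2$.
- Biswas and Topp proved Lipschitz continuity for $sp>p-1$. Biswas and Sen extended it to $p<2/(1-s)$.
- Giovagnoli, Jesus and Silvestre [GJS] proved that $(s,p)$-harmonic functions are $C^{1,\alpha}_{\rm loc}$, with $\alpha=\alpha(n,s,p)>0$, when $2\le p<2/(1-s)$.

To my knowledge, $C^1$ regularity is open for $1<p<2$, and even Lipschitz regularity is open for $p\ge2/(1-s)$. We settle both ranges.

**Theorem A.** *Let $1<p\le2$ and $0<s<1$. There are $\alpha,C>0$, depending only on $n,s,p$, such that every $(s,p)$-harmonic function in $\Omega$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$. Whenever $B_{2r}(x_0)\Subset\Omega$,*
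$$r\|\nabla u\|_{L^\infty(B_r(x_0))}+r^{1+\alpha}[\nabla u]_{C^\alpha(B_r(x_0))}\le C\,\mathcal N(u;B_{2r}(x_0)).$$

**Theorem B.** *Let $p\ge2/(1-s)$. Every $(s,p)$-harmonic function in $\Omega$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$ for every $\alpha<\min\{1,p-2\}$.*

Neither proof relies on [GJS]. Together with that result they give the full answer.

**Corollary.** *For all $s\in(0,1)$ and $p\in(1,\infty)$ there is $\alpha=\alpha(n,s,p)>0$ such that all $(s,p)$-harmonic functions are locally $C^{1,\alpha}$.*

In Theorem B the exponent is universal, but my bound for the norm also depends on a quantity measuring how far $u$ is from being constant. I do not claim the linear estimate of Theorem A in that range.

**The idea taken from Banerjee and Verma.** Following Imbert and Silvestre, they estimate $u-q\cdot x$ uniformly in the slope $q$ by a dichotomy. For small $q$, the equation is elliptic where $\nabla(u-q\cdot x)$ is large. For large $q$, it is elliptic where that gradient is small. In each case one slides test functions whose gradients lie in the elliptic region, and then iterates an improvement of flatness.

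We use this scheme with $\nabla u$ confined to a ball $B_L(q)$, where either $q=0$ or $|q|\ge4L$. The borderline case of Theorem B uses a similar split into scales of small and large slope.

The new obstacle is that the linearized kernel $|u(x)-u(y)|^{p-2}k(x-y)$ has no upper bound when $p<2$. But the contact gradient is nonzero, so an error in the *values* of $u$ can be cancelled by moving the *points*. This perturbs only the explicit kernel $k$.

**Other credits.** Doubling of variables is the method of Ishii and Lions, applied to this operator by Biswas and Topp. The alternative "the gradient bound drops or the solution is flat" is classical, and [GJS] use it with an analogue of Lemma 5 for $p\ge2$. The deformation in Section 3 is inspired by Caffarelli's sup-convolutions with variable radius.

## 2. Tools

Until Section 5, the constants $c,C>0$ are *universal*: they depend only on $n,s,p$. Set
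$$\sigma=2-p(1-s),\qquad\text{so that}\qquad p-1-sp=1-\sigma .$$
We use the elementary facts
$$J(b)-J(a)\asymp(b-a)(|a|+|b|)^{p-2}\qquad(a<b),\tag{2.1}$$
$$|J(a+h)-J(a)|\le C\min\{|h|^{p-1},|a|^{p-2}|h|\}\qquad(p\le2),\tag{2.2}$$
$$\int_{B_r}|P\cdot z|^{p-2}|z|^2k(z)\,dz=C|P|^{p-2}r^{2-\sigma}\qquad(P\ne0).\tag{2.3}$$

Let $u$ be continuous in $U$ and satisfy the integrability condition of Section 1. We call $u$ a *viscosity solution* of $\mathcal Lu=f$ in $U$ if the following holds. Suppose $\varphi\in C^2$ touches $u$ from above at $x$ in $B_r(x)\Subset U$, with $\nabla\varphi(x)\neq0$. Let $\varphi_r$ equal $\varphi$ in that ball and $u$ elsewhere. Then $\mathcal L\varphi_r(x)\ge f(x)$. For touching from below, the reverse inequality holds.

We need two published results.

**(R1)** [BLS, GL] An $(s,p)$-harmonic function is locally bounded and continuous. If $B_4\Subset\Omega$ and $0<\gamma<\min\{1,sp/(p-1)\}$, then $[u]_{C^\gamma(B_3)}\le C_\gamma\,\mathcal N(u;B_4)$.

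**(R2)** [KKL] A continuous $(s,p)$-harmonic function is a viscosity solution of $\mathcal Lu=0$.

For a $C^2$ diffeomorphism $T$ of $\mathbb R^n$ with $T(0)=0$, put $k_T(z)=k(Tz)|\det T'(z)|$.

**Lemma 1.** *Let $u$ be a viscosity solution of $\mathcal Lu=f$, touched from above at $x$ by a $C^2$ function with gradient $P\ne0$. Then*
$$\mathrm{PV}\!\int J(u(x+Tz)-u(x))\,k_T(z)\,dz$$
*exists, is finite, does not depend on $T$, and is at least $f(x)$. For touching from below, the same holds with "at most".*

*Proof.* Take $x=0$ and $u(0)=0$, and let $\varphi$ be the test function. By (2.1)–(2.3), $[J(\varphi)-J(P\cdot z)]k$ is integrable near $0$. For small $r<r_0$,
$$\int_{r<|z|<r_0}[J(\varphi)-J(u)]k=\mathcal L\varphi_{r_0}(0)-\mathcal L\varphi_r(0)\le\mathcal L\varphi_{r_0}(0)-f(0),$$
and the integrand is nonnegative. Hence $g=[J(u)-J(P\cdot z)\mathbf 1_{B_1}]k$ is integrable, and $\int g=\lim_{r\to0}\mathcal L\varphi_r(0)\ge f(0)$.

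After changing variables, it remains to show that $\int_{B_1\setminus T(B_r)}J(P\cdot z)k\to0$. By oddness, this integral vanishes if $T(B_r)$ is replaced by the ellipsoid $T'(0)B_r$. The two sets differ by a set of measure $O(r^{n+1})$ on which $|z|\asymp r$. So the error is $O(r^{p-sp})$. ∎

For two points $x\ne y$ we always write
$$a=x-y,\qquad d=|a|,\qquad \hat a=a/d,\qquad D=u(x)-u(y),$$
$$X(z)=u(x+z)-u(x),\qquad Y(z)=u(y+z)-u(y),\qquad \tilde Y=Y\circ T .$$

## 3. Lipschitz continuity for all $s$ and $p$

**Proposition 2.** *Let $u$ be $(s,p)$-harmonic near $\bar B_4$, with $\mathcal N(u;B_4)\le1$. Put $\nu=1$ if $p\le2$, and*
$$\nu=\min\Big\{1,\ \inf_{|t|\le1}\int_{|\xi|>2}|u(\xi)-t|^{p-2}k(\xi)\,d\xi\Big\}\quad\text{if }p>2 .$$
*If $\nu>0$, then $u$ is Lipschitz in $B_1$ with constant $C/\nu$.*

*Proof.* Let $\eta(x)=(4-|x|^2)_+^3$ and let $K$ be large. It suffices to show that
$$\Phi(x,y)=u(x)-u(y)-K|x-y|/\eta(x)\le0\quad\text{on }B_2\times\bar B_3$$
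when $K=C/\nu$.

Suppose $M=\sup\Phi>0$. On $\{\Phi\ge M/2\}$, the distance $|x-y|$ is bounded below by continuity, and $|x-y|\le2\eta(x)/K$. So the supremum is attained at some $x\neq y$ with $y\in B_3$. Put $h=d/\eta(x)\le2/K$. Then $D=M+Kh$.

The function $u$ is touched from above at $x$ and from below at $y$. The gradients are positive multiples of $v=\hat a-h\nabla\eta(x)$ and of $\hat a$, so both are nonzero.

*Step 1: a deformation that is conformal at $x$.* Let $\ell=2-|x|$, so that $\eta(x)\asymp\ell^3$ and $|\nabla\eta(x)|\le C\ell^2$. Put $\lambda=|v|$. Choose a rotation $O$ such that $Q=\lambda O$ satisfies $Q^{\mathsf T}\hat a=v$ and $|Q-I|\le Ch\ell^2$. The matrix
$$H=d^{-1}\big(I-h\,\hat a\,\nabla\eta(x)^{\mathsf T}-Q\big)$$
satisfies $H^{\mathsf T}\hat a=0$ and $|H|\le C/\ell$.

Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. Let $e(\xi)$ be the unit vector in the direction of
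$$\hat a+\chi\big((\xi-x)/\ell\big)H(\xi-x).$$
This vector has length at least $1$. We have $e(x)=\hat a$ and $e'(x)=H$. The derivatives of $e$ of order $j=1,2$ are $O(\ell^{-j})$ and are supported in $B_\ell(x)$, where $|\nabla^i\eta|\le C\ell^{3-i}$ for $i\le2$. Hence $\|\eta e\|_{C^2}\le C$.

For large $K$, the map $S(\xi)=\xi-h\eta(\xi)e(\xi)$ is therefore a diffeomorphism, with $S(x)=y$ and $S'(x)=Q$. Put $Tz=S(x+z)-y$. Since $Q$ is conformal,
$$|Tz|=\lambda|z|\big(1+O(h\min\{1,|z|\})\big),\qquad\det T'(z)=\lambda^n\big(1+O(h\min\{1,|z|\})\big).$$
Consequently
$$|\lambda^{sp}k_T-k|\le Ch\min\{1,|z|\}\,k.\tag{3.1}$$

*Step 2: comparison.* For $\xi\in B_2$, the inequality $\Phi(\xi,S\xi)\le M$ says that $u(\xi)-u(S\xi)\le D$. Outside $B_2$ we have $S\xi=\xi$. Thus $\tilde Y\ge X$ everywhere, and $\tilde Y=X+D$ when $x+z\notin B_2$.

Lemma 1 gives $\mathrm{PV}\!\int[J(X)k-\lambda^{sp}J(\tilde Y)k_T]\ge0$. Therefore
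$$\int[J(\tilde Y)-J(X)]\lambda^{sp}k_T\le\int|X|^{p-1}|k-\lambda^{sp}k_T|\le Ch .$$
The last step uses (3.1), the tail bound, and (R1) with $\gamma(p-1)+1>sp$. Such a $\gamma$ exists because $p>sp$.

By (2.1), the left side is at least
$$cD\int_{|\xi|>2}\big(|u(\xi)-u(x)|+D\big)^{p-2}k(\xi)\,d\xi\ge c\nu D\ge c\nu Kh .$$
For $p\le2$, the first inequality follows by integrating only over $B_3\setminus B_2$. So $K\le C/\nu$, and a larger $K$ gives a contradiction. ∎

If $u$ is not a.e. constant, then it is not a.e. constant outside a sufficiently small ball about any given point. After rescaling, this gives $\nu>0$. Hence **every $(s,p)$-harmonic function is locally Lipschitz.**

## 4. Proof of Theorem A

In this section $1<p\le2$, so $sp\le\sigma<2$. Put
$$W(\rho)=\max\{1,\rho\}^{sp/2},\qquad\kappa=\min\{p-1,sp/4\},\qquad\theta=\kappa(2-\sigma)/16 .$$
Note that $\kappa+sp/2<sp$ and $2\theta\le\kappa/4$.

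Call $(q,L)\in\mathbb R^n\times(0,\infty)$ *admissible* if $q=0$ (small slope) or $|q|\ge4L$ (large slope). We work under the following hypothesis.

**(H)** The function $u$ is bounded and Lipschitz on $\mathbb R^n$. It is a viscosity solution of $\mathcal Lu=f$ in $B_4$, where $|f(x)-f(y)|\le A|x-y|^{p-1}$. The pair $(q,L)$ is admissible, $|q|+L=1$, and $|\nabla u(x)-q|\le LW(|x|)$ a.e.

Under (H), we have $3/5\le|q+Le|\le1$ for every unit vector $e$. Also, for $x,y\in B_2$,
$$|X|+|Y|\le C|z|W(|z|),\qquad|X-Y|\le CLd\,W(|z|).\tag{4.1}$$

### 4.1 An estimate uniform in the slope

**Lemma 3.** *Assume (H). Let $x\in B_2$ and $0<h\le\rho$. Suppose $|g|\le CLhW(\rho)$ on the shell $\Sigma_\rho=\{\rho/2<|z|\le\rho\}$. Then*
$$\int_{\Sigma_\rho}|J(X+g)-J(X)|\,k\le C'LW(\rho)\,h^{p-1}\rho^{-sp}.$$

*Proof.* If $LW(\rho)\ge1/8$, use the first bound in (2.2) together with $(LW)^{p-1}\le8LW$.

Otherwise $|q|>7/8$, and $|\nabla u-q|\le3LW(\rho)<3/8$ on $B_\rho(x)$. So $X$ increases at rate at least $1/2$ in the direction of $q$. Integrating along these lines gives $\int_{B_\rho}|X|^{p-2}\le C\rho^{n+p-2}$. Now use the second bound in (2.2) and $h\rho^{p-2}\le h^{p-1}$. ∎

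### 4.2 The test functions

Let $\omega(t)=t-\frac{t^{1+\theta}}{2(1+\theta)}$ on $[0,1]$, extended with slope $1/2$. It is concave, and $1/2\le\omega'\le1$.

Take a closed ball $\mathcal B$, an interior point $x_0$, a vector $q_0$, and numbers $b\ge0$, $\varepsilon>0$ with $b+\varepsilon\le L$. On $\mathcal B\times\mathcal B$ define
$$\Phi(x,y)=u(x)-u(y)-G(x-y)-16\varepsilon\big(|x-x_0|^2+|y-x_0|^2\big),$$
$$G(a)=q_0\cdot a+b|a|+\varepsilon\omega(|a|).$$
If $\Phi\le0$ and $u$ is differentiable at $x_0$, then
$$|\nabla u(x_0)-q_0|\le b+\varepsilon.\tag{4.2}$$

Suppose instead that $\Phi$ has a positive maximum $M$ at $(x,y)$, with both points at distance at least $1/4$ from $\partial\mathcal B$. Then $d>0$. Put
$$P=\nabla G(a)+32\varepsilon(x-x_0),\qquad P'=\nabla G(a)-32\varepsilon(y-x_0).$$
Use maximality, the concavity of $\omega$, and the inequality $|a+v|\le d+\hat a\cdot v+|v|^2/(2d)$. Whenever $x+z,\ y+z'\in\mathcal B$, they give
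$$X(z)-Y(z')\le P\cdot z-P'\cdot z'+\frac{L}{2d}|z-z'|^2+16\varepsilon(|z|^2+|z'|^2).\tag{4.3}$$
Taking $z'=0$ or $z=0$ shows that $u$ is touched from above at $x$ with gradient $P$, and from below at $y$ with gradient $P'$.

There is a universal $d_1>0$ such that
$$\int_{d<|z|<4d}(Y-X)_+\,dz\ge c\,\varepsilon d^{\,n+1+\theta}\qquad\text{if }d\le d_1.\tag{4.4}$$
Indeed, for $z\in B_{d/2}(2a)$, the inequality $\Phi(x+z+a,y+z)\le M$ gives
$$\begin{aligned}(Y-X)(z)+(Y-X)(z+a)&=2D-[u(x+z+a)-u(y+z)]\\&\ge M+\varepsilon[2\omega(d)-\omega(2d)]-C\varepsilon d^2\ \ge\ c\,\varepsilon d^{1+\theta}.\end{aligned}$$
Here we used $|v+v'|^2\le2|v|^2+2|v'|^2$ on the quadratic terms. Integrating over $B_{d/2}(2a)$ proves (4.4).

### 4.3 The gradient bound drops, or the solution is flat

**Lemma 4.** *There are universal $\delta_0\in(0,1/2)$ and $C_0$ with the following property. Let $0<\delta\le\delta_0$ and $R=\max\{10,\delta^{-2/(sp)}\}$. Assume (H) with $A\le\delta L$, and assume $|\nabla u-q|\le L$ a.e. in $B_R$. Then one of the following holds:*

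1. *$|\nabla u-q|\le(1-\delta)L$ a.e. in $B_1$;*
2. *$\int_{B_1}|\nabla u-q-Le|^2\le C_0\delta L^2$ for some unit vector $e$.*

*Proof.* Use §4.2 with $\mathcal B=\bar B_4$, $q_0=q$, $\varepsilon=\delta L$ and $b=L-2\varepsilon$. If (1) fails, then by (4.2) there is $x_0\in B_1$ for which $\Phi$ has a positive maximum, at $(x,y)$ say.

The gradient bound gives $|x-x_0|^2+|y-x_0|^2<d/8$. Hence $d<1/4$ and $x,y\in B_2$. With $\zeta=P-P'$, we have
$$D\ge q\cdot a+(L-2\varepsilon)d,\qquad|P'-q-L\hat a|\le C\varepsilon,\qquad|\zeta|\le C\varepsilon\sqrt d.\tag{4.5}$$
Put $v=P'/|P'|^2$. For small $\delta_0$, we have $|P|,|P'|\in[1/2,2]$ and $(q+L\hat a)\cdot v\ge1/2$.

*Step 1: moving the points.* Define
$$Tz=z+t(z)v,\qquad t(z)=\frac{\zeta\cdot z+N\varepsilon|z|^2}{1+|z|^2/d}.$$
We choose a large universal $N$, and then a small $\delta_0$, so that
$$X\le\tilde Y\qquad\text{for }|z|\le R-3.\tag{4.6}$$

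If $|z|\le\sqrt d$, then $t-\zeta\cdot z\ge N\varepsilon|z|^2/4$ and $|t|\le2N\varepsilon\sqrt d\,|z|$. So (4.3) gives, with $C$ independent of $N$,
$$X-\tilde Y\le\zeta\cdot z-t+Ct^2/d+C\varepsilon|z|^2\le\big(-N/4+CN^2\varepsilon+C\big)\varepsilon|z|^2\le0 .$$

If $\sqrt d\le|z|\le R-3$, then $N\varepsilon d/4\le t\le2N\varepsilon d$. The gradient bound in $B_R$ and (4.5) give
$$X-\tilde Y\le q\cdot(a-tv)+L|a-tv|-D\le2\varepsilon d-t/2+2t^2/d\le0 .$$
This proves (4.6).

With $N$ now fixed, direct differentiation gives
$$\frac{|t|}{|z|}+|\nabla t|\le\frac{C\varepsilon d}{\sqrt d+|z|},\qquad|\nabla^2t|\le C\varepsilon .$$
For small $\delta_0$, the map $T$ is thus a diffeomorphism, $k/2\le k_T\le2k$, and
$$|k_T-k|\le\frac{C\varepsilon d}{\sqrt d+|z|}\,k\ \text{ on }\mathbb R^n,\qquad|k_T(z)-k_T(-z)|\le C\varepsilon|z|\,k(z)\ \text{ on }B_d.\tag{4.7}$$
The second bound follows by comparing $k_T$ with the even kernel $k_{T'(0)}$.

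*Step 2: using the equation.* For $|z|\ge d$ put $Z=X$. For $|z|<d$ let $Z(z)$ be the point of the interval $[X(z),\tilde Y(z)]$ nearest to $P\cdot z$.

On $B_d$ we have $P'\cdot Tz=P'\cdot z+t\ge P\cdot z$. So (4.3) gives $X\le P\cdot z+C|z|^2/d$ and $\tilde Y\ge P\cdot z-C|z|^2/d$ there. Hence
$$|Z-P\cdot z|\le C|z|^2/d\qquad\text{on }B_d.\tag{4.8}$$
Since $J$ is increasing,
$$J(X)k-J(\tilde Y)k_T\le J(Z)(k-k_T)+\begin{cases}-\frac12[J(\tilde Y)-J(X)]\,k,&|z|\le R-3,\\[2pt] 2\,|J(\tilde Y)-J(X)|\,k,&|z|>R-3.\end{cases}\tag{4.9}$$
By Lemma 1, the principal value integral of the left side is at least $-\varepsilon d^{p-1}$. We now bound the error terms on the right.

On $B_d$, by (2.2), (2.3), (4.7) and (4.8),
$$\int_{B_d}|J(Z)-J(P\cdot z)|\,|k-k_T|\le C\varepsilon d^{\,1-\sigma+1/2}.$$
By oddness and (4.7),
$$\Big|\mathrm{PV}\!\int_{B_d}J(P\cdot z)(k-k_T)\Big|\le C\varepsilon\int_{B_d}|z|^pk\le C\varepsilon d^{\,2-\sigma}.$$
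Outside $B_d$, use (4.1), (4.7) and $(\sqrt d+|z|)^{-1}\le d^{-\kappa/2}|z|^{\kappa-1}$:
$$\int_{|z|\ge d}|J(Z)|\,|k-k_T|\le C\varepsilon d^{1-\kappa/2}\int_d^\infty\rho^{\kappa-\sigma-1}W(\rho)\,d\rho\le C\varepsilon d^{\,1-\sigma+\kappa/2}.$$
Finally, $|\tilde Y-X|\le CLdW(|z|)$, by (4.1) and $|t|\le C\varepsilon d$. Lemma 3 with $h=d$, summed over dyadic shells, gives
$$\int_{|z|>R-3}|J(\tilde Y)-J(X)|\,k\le CLR^{-sp/2}d^{p-1}\le C\varepsilon d^{p-1}.$$

Note that $d^{p-1}=d^{1-\sigma+sp}\le d^{1-\sigma+\kappa/2}$. Insert these bounds in (4.9), and use (2.1) with $|X|+|\tilde Y|\le C|z|$ on $B_4$. We obtain
$$\int_{B_4}(\tilde Y-X)\,|z|^{-n-\sigma}dz\le C\varepsilon d^{\,1-\sigma+\kappa/2},\tag{4.10}$$
with a nonnegative integrand.

*Step 3: $d$ is not small.* On $B_4$ we have $|\tilde Y-Y|\le C\varepsilon\min\{\sqrt d\,|z|,d\}$. If $d\le d_1$, then (4.4) and (4.10) give
$$d^\theta\le C(d^{\kappa/2}+d^{1/2}).$$
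Since $\theta<\kappa/2<1/2$, we conclude that $d\ge d_0$ for a universal $d_0>0$. The factor $\varepsilon$ has cancelled, so $d_0$ does not depend on $\delta$.

*Step 4: flatness.* Now (4.10) gives $\int_{B_4}(Y-X)\le C\varepsilon$. By (4.5), for a.e. $z$,
$$(Y-X)(z)\ge d\int_0^1\big[L-\hat a\cdot(\nabla u-q)\big](y+z+\tau a)\,d\tau-2\varepsilon d .$$
The bracket is nonnegative in $B_R$. Integrating over $z\in B_4$ therefore gives
$$\int_{B_1}[L-\hat a\cdot(\nabla u-q)]\le C\varepsilon.$$
In $B_1$ we have $|\nabla u-q-L\hat a|^2\le2L[L-\hat a\cdot(\nabla u-q)]$. So (2) holds with $e=\hat a$. ∎

### 4.4 Flatness controls the gradient

**Lemma 5.** *There is a universal $\eta_0>0$ with the following property. Assume (H) with $A\le L$. Let $q'=q+Le$ with $|e|=1$, and suppose $\operatorname{osc}_{B_1}(u-q'\cdot x)\le\eta_0L$. Then $|\nabla u-q'|\le L/8$ a.e. in $B_{1/2}$.*

*Proof.* Use §4.2 with $\mathcal B=\bar B_1$, $x_0\in B_{1/2}$, $q_0=q'$, $b=0$ and $\varepsilon=L/8$. By (4.2), it suffices to exclude a positive maximum.

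At such a maximum, flatness gives $d<16\eta_0$. The bound $|\nabla u-q'|\le2L$ in $B_1$ gives $|x-x_0|^2+|y-x_0|^2<d$. For small $\eta_0$ we thus have
$$x,y\in B_{3/4},\qquad |P|,|P'|\in[2/5,2],\qquad|P-P'|\le CL\sqrt d.$$
By Lemma 1,
$$-Ld^{\,1-\sigma+sp}\le\mathrm{PV}\!\int[J(X)-J(Y)]\,k.\tag{4.11}$$

Put $r=d^{1+\kappa/8}$. By (4.3), on $B_r$ we have $X\le P\cdot z+CL|z|^2/d$ and $Y\ge P'\cdot z-CL|z|^2/d$. So (2.2) and (2.3) give
$$\mathrm{PV}\!\int_{B_r}[J(X)-J(Y)]\,k\le CL\,r^{2-\sigma}/d=CLd^{\,1-\sigma+2\theta}.$$

Next, (4.3) for $|z|\le\sqrt d$ and (4.1) elsewhere give
$$(X-Y)_+\le CL\min\{\sqrt d\,|z|,d\}\,W(|z|).$$
Apply Lemma 3 on the shells $\rho=2^jr$, $j\ge1$, with $g=-(X-Y)_+$ and $h=\min\{\sqrt d\rho,d\}$. Since $h^{p-1}\le d^{p-1}(\rho/\sqrt d)^\kappa$, summation gives
$$\int_{|z|>r}[J(X)-J(Y)]_+k\le CLd^{\,p-1-\kappa/2}r^{\kappa-sp}\le CLd^{\,1-\sigma+\kappa/4}.$$

Finally, (2.1), (4.1) and (4.4) give
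$$\int_{d<|z|<4d}[J(Y)-J(X)]_+k\ge cLd^{\,1-\sigma+\theta}.$$
So (4.11) implies $d^\theta\le Cd^{2\theta}$. This is impossible when $\eta_0$ is small. ∎

### 4.5 Iteration

In case (2) of Lemma 4, the function $(u-(q+Le)\cdot x)/L$ is $2$-Lipschitz in $B_1$. Its gradient therefore has $L^{2n}(B_1)$ norm at most $C\delta^{1/(2n)}$. By Morrey's inequality, its oscillation is at most $C\delta^{1/(2n)}$. Fix a universal $\delta\le\delta_0$ that makes this at most $\eta_0$. This also fixes $R$.

Under the hypotheses of Lemma 4, the two lemmas give
$$|\nabla u-q'|\le L'\ \text{ a.e. in }B_{1/2},\qquad(q',L')=(q,(1-\delta)L)\ \text{ or }\ (q+Le,L/8).\tag{4.12}$$
Both pairs are admissible. For the second, note that $|q+Le|\ge L$.

Now let $u$ be $(s,p)$-harmonic near $\bar B_4$, with $\mathcal N(u;B_4)\le1$. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. By Proposition 2, $v=\chi u$ has a universal Lipschitz bound. It is a viscosity solution of $\mathcal Lv=f$ in $B_{1/2}$, where
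$$f(x)=\int_{|\xi|>3/4}\big[J(v(\xi)-u(x))-J(u(\xi)-u(x))\big]k(\xi-x)\,d\xi .$$
By (2.2) and the tail bound, $|f(x)-f(y)|\le C|x-y|^{p-1}$. After dividing $v$ by a universal constant, we may assume that $|\nabla v|\le1$ and that this Hölder constant is at most $1$.

Fix $x_0\in B_{1/4}$. Choose a universal $r_0\le1/4$ with $3r_0^{sp}\le\delta$, and put
$$\rho=16^{-2/(sp)}/(2R),\qquad r_j=\rho^jr_0.$$
We construct admissible pairs $(q_j,L_j)$ such that
$$8^{-j}\le L_j\le(1-\delta)^j,\qquad|\nabla v(x)-q_j|\le L_jW(|x-x_0|/r_j)\ \text{ a.e.}\tag{4.13}$$
Start with the pair $(0,1)$. Given the $j$-th pair, put $m=|q_j|+L_j\le3$ and consider
$$x\mapsto\frac{v(x_0+r_jx/R)}{m\,r_j/R}.$$
This function satisfies the hypotheses of Lemma 4 with the pair $(q_j/m,L_j/m)$. The gradient bounds follow from (4.13). Since $\rho^{sp}\le1/8$, its right-hand side has Hölder constant
$$A\le m^{1-p}(r_j/R)^{sp}\le3r_j^{sp}/m\le\delta L_j/m.$$

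By (4.12) we obtain an admissible pair with $L_j/8\le L_{j+1}\le(1-\delta)L_j$ and $|q_{j+1}-q_j|\le L_j$. It satisfies $|\nabla v-q_{j+1}|\le L_{j+1}$ in $B_{r_j/(2R)}(x_0)$. Outside this ball,
$$|\nabla v-q_{j+1}|\le2L_jW\Big(\frac{|x-x_0|}{r_j}\Big)\le16L_{j+1}\Big(\frac{2R|x-x_0|}{r_j}\Big)^{sp/2}=L_{j+1}\Big(\frac{|x-x_0|}{r_{j+1}}\Big)^{sp/2}.$$
This completes the induction.

Hence, for every $x_0\in B_{1/4}$, the essential oscillation of $\nabla v$ on $B_{r_j}(x_0)$ is at most $2(1-\delta)^j$. It follows that $\|u\|_{C^{1,\alpha}(B_{1/4})}\le C$, with $\alpha=\log(1-\delta)/\log\rho$. Scaling and covering give Theorem A. ∎

## 5. Proof of Theorem B

Now $p>2$ and $\sigma\le0$. Put $\mu=\min\{1,p-2\}$ and fix $0<\alpha<\mu$.

Constant solutions are trivial. So, by Section 3 and rescaling about a given point, we may assume that $u$ is $(s,p)$-harmonic and Lipschitz in $B_8$, and is not a.e. constant outside $B_8$. From now on, constants may depend on $u$ and $\alpha$. They do not depend on the parameters $x_0,e,r,h,N$ below.

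### 5.1 Difference quotients

Since $p-1-sp\ge1$, the integral $\mathcal Lu$ converges absolutely and is continuous in $B_7$. By Fubini's theorem, it vanishes there pointwise.

Take $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Put $k_1=\chi k$ and $k_2=k-k_1$. The equation reads
$$\int J(u(x+z)-u(x))k_1(z)\,dz+F(x,u(x))=0,\qquad F(x,t)=\int J(u(\xi)-t)k_2(\xi-x)\,d\xi .$$
We have
$$|J'(t)-J'(t')|\le C|t-t'|^\mu(|t|+|t'|)^{p-2-\mu}.\tag{5.1}$$
Hence $F$ is locally $C^{1,\mu}$. For a unit vector $e$, the functions
$$V(x)=-\partial_tF(x,u(x)),\qquad b(x)=e\cdot(\nabla_xF)(x,u(x))$$
therefore belong to $C^\mu(\bar B_2)$. Since $u$ is not constant outside $B_8$, we have $V\ge c>0$ on $\bar B_2$.

Let $g_h(x)=(u(x+he)-u(x))/h$. Subtracting the equations at $x+he$ and at $x$ gives, for $x\in B_2$,
$$\int K_h(x,\xi)\big(g_h(\xi)-g_h(x)\big)d\xi-V(x)g_h(x)+b(x)=O(h^\mu),\tag{5.2}$$
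where
$$K_h(x,\xi)=k_1(\xi-x)\int_0^1J'\big((1-\tau)[u(\xi)-u(x)]+\tau[u(\xi+he)-u(x+he)]\big)\,d\tau\ \ge0.$$

### 5.2 An oscillation inequality

Fix $x_0\in B_1$. From here on, balls with no indicated center are centered at $x_0$. Put
$$E(\rho)=\operatorname*{ess\,osc}_{B_\rho}\partial_eu,\qquad m(\rho)=\rho^{-1}\operatorname*{osc}_{B_\rho}u .$$
Both are bounded for $\rho\le4$. Let $N\ge4$ and $r$ be powers of $2$ with $2Nr\le1$, and let $0<h<r$.

Put $\phi(x)=E(2Nr)\,(|x-x_0|/r-1)_+$. On $\bar B_{Nr}$, let $x_1$ maximize $g_h-\phi$, and let $x_2$ minimize $g_h+\phi$. The oscillation of $g_h$ on that ball is at most $E(2Nr)$, so both points can be chosen in $\bar B_{2r}$. Then
$$g_h(x_1)-g_h(x_2)\ge\operatorname*{osc}_{B_r}g_h .$$
Moreover, for $\xi\in B_{Nr}$,
$$g_h(\xi)-g_h(x_1)\le E(2Nr)\frac{|\xi-x_1|}r,\qquad g_h(\xi)-g_h(x_2)\ge-E(2Nr)\frac{|\xi-x_2|}r .$$
Subtract (5.2) at $x_2$ from (5.2) at $x_1$. This gives
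$$\begin{aligned}\Big(V(x_1)+\int_{B_{Nr}^c}K_h(x_1,\xi)\,d\xi\Big)\operatorname*{osc}_{B_r}g_h\le{}&E(2Nr)\sum_{i=1}^2\int_{B_{Nr}}K_h(x_i,\xi)\frac{|\xi-x_i|}r\,d\xi\\&+\int_{B_{Nr}^c}|K_h(x_1,\xi)-K_h(x_2,\xi)|\,|g_h(\xi)-g_h(x_2)|\,d\xi+Cr^\mu.\end{aligned}$$

In $B_{Nr}$, the argument of $J'$ is bounded both by $C|\xi-x_i|$ and by $2Nr\,m(2Nr)$. Hence
$$K_h(x_i,\xi)\le C\big(Nr\,m(2Nr)\big)^{\mu/2}|\xi-x_i|^{-n-\sigma-\mu/2}.$$
On a shell $\rho\le|\xi-x_0|<2\rho$ with $Nr\le\rho\le1$, inequality (5.1) and $\sigma\le0$ give
$$|K_h(x_1,\xi)-K_h(x_2,\xi)|\le C(r/\rho)^\mu\rho^{-n}.$$
Both kernels vanish when $|\xi-x_0|\ge2$. Letting $h\to0$, we obtain
$$(1+I(r))E(r)\le CN(Nr)^{-\sigma}m(2Nr)^{\mu/2}E(2Nr)+C\sum_{\substack{\rho\text{ dyadic}\\Nr\le\rho\le1}}\Big(\frac r\rho\Big)^\mu E(4\rho)+Cr^\mu,\tag{5.3}$$
where
$$I(r)=\inf_{x\in\bar B_{2r}}\int_{B_{Nr}^c}J'(u(\xi)-u(x))\,k_1(\xi-x)\,d\xi .$$

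Let $S(r)$ be the maximum of $1$ and of the numbers $\rho^{-\alpha}E(\rho)$, over dyadic $\rho\in[r,4]$. By (5.3),
$$r^{-\alpha}E(r)\le C_1\Big[\frac{N^2(Nr)^{-\sigma}m(2Nr)^{\mu/2}}{1+I(r)}+N^{\alpha-\mu}+r^{\mu-\alpha}\Big]S(2r).\tag{5.4}$$
Fix $N$ so that $C_1N^{\alpha-\mu}\le1/3$. Call a dyadic $r\le2$ *good* if $2Nr\le1$ and the factor multiplying $S(2r)$ in (5.4) is at most $1$. Otherwise call $r$ *bad*.

We have $S(r)=S(2r)$ for good $r$, and $S(r)\le2S(2r)$ always. It therefore suffices to bound the number of bad radii, uniformly in $x_0$ and $e$.

### 5.3 Counting bad radii

If $\sigma<0$, all sufficiently small radii are good, uniformly in $x_0$ and $e$.

Let $\sigma=0$. By (5.4), there is $\eta>0$ such that all but a bounded number of the bad radii satisfy
$$2Nr\le1/8,\qquad m(2Nr)\ge\eta,\qquad I(r)\le1/\eta.\tag{5.5}$$
Call a dyadic $\rho\le1/8$ *steep* if $m(\rho)\ge\eta$. We show that each steep scale well above $Nr$ contributes a fixed amount to $I(r)$.

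Let $\rho\ge C_\eta Nr$ be steep, and let $x\in\bar B_{2r}$. Some $\xi_0\in\bar B_\rho$ satisfies $|u(\xi_0)-u(x)|\ge\eta\rho/2$. By the Lipschitz bound, every $\xi\in B_{c\eta\rho}(\xi_0)$ satisfies
$$|u(\xi)-u(x)|\ge\eta\rho/4,\qquad c\eta\rho\le|\xi-x|\le3\rho .$$
For large $C_\eta$, this ball is disjoint from $B_{Nr}$. It contributes at least $c_\eta\rho^{p-2-sp}=c_\eta$ to the integral defining $I(r)$. As $\rho$ varies, the overlap of these balls is bounded in terms of $\eta$. Hence
$$I(r)\ge c'_\eta\,\#\{\text{steep }\rho\ge C_\eta Nr\}.$$

Take any $Z$ distinct radii satisfying (5.5), and apply this inequality to the smallest of them. Each of the radii, multiplied by $2N$, is steep. So $1/\eta\ge c'_\eta(Z-C'_\eta)$, which bounds $Z$.

In both cases $S$ is bounded. Thus $E(r)\le Cr^\alpha$, uniformly over $x_0$ in the unit ball and over unit vectors $e$. Hence $\nabla u$ is $C^\alpha$ in the unit ball, and Theorem B is proved. ∎

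## References

- A. Banerjee, R. B. Verma, *$C^{1,\alpha}$ regularity for degenerate fully nonlinear elliptic equations with Neumann boundary conditions*, arXiv, 2019.
- A. Biswas, A. Sen, *Improved Hölder regularity of fractional $(p,q)$-Poisson equation with regular data*, arXiv, 2025.
- A. Biswas, E. Topp, *Lipschitz regularity of fractional $p$-Laplacian*, Ann. PDE (2025).
- V. Bögelein, F. Duzaar, N. Liao, G. Molica Bisci, R. Servadei, *Regularity for the fractional $p$-Laplace equation* and *Gradient regularity for $(s,p)$-harmonic functions*, arXiv, 2024.
- [BLS] L. Brasco, E. Lindgren, A. Schikorra, *Higher Hölder regularity for the fractional $p$-Laplacian in the superquadratic case*, Adv. Math. 338 (2018).
- L. Caffarelli, *A Harnack inequality approach to the regularity of free boundaries, Part I*, Rev. Mat. Iberoamericana 3 (1987).
- A. Di Castro, T. Kuusi, G. Palatucci, *Local behavior of fractional $p$-minimizers*, Ann. Inst. H. Poincaré C 33 (2016).
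- [GL] P. Garain, E. Lindgren, *Higher Hölder regularity for the fractional $p$-Laplace equation in the subquadratic case*, Math. Ann. 390 (2024).
- [GJS] D. Giovagnoli, D. Jesus, L. Silvestre, *$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions*, arXiv, 2025.
- C. Imbert, L. Silvestre, *$C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations*, Adv. Math. 233 (2013).
- H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).
- [KKL] J. Korvenpää, T. Kuusi, E. Lindgren, *Equivalence of solutions to fractional $p$-Laplace type equations*, J. Math. Pures Appl. 132 (2019).
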